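# Fargues–Scholze L-packets are finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fargues–Scholze correspondence has finite fibres for every connected reductive group over every $p$-adic field, with no condition on $p$ or on the ramification of the group. The same holds in characteristic $p$ when $p$ is good for the group. Over $p$-adic fields, the depth of a representation exceeds the depth of its parameter by at most a constant. The proof is a stationary phase argument for Hecke operators on the Fargues–Fontaine curve. It uses no classification of representations.

## 1. Introduction

Let $F$ be a non-archimedean local field with uniformizer $\varpi$ and residue field $\mathbb F_q$ of characteristic $p$. Let $G$ be a connected reductive $F$-group, let $\ell\ne p$, and let $L$ be $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$.

The local Langlands conjecture predicts a finite-to-one map from irreducible representations of $G(F)$ to parameters. Aubert, Baum, Plymen and Solleveld [ABPS] establish it for inner forms of $\mathrm{SL}_n$. A key step in their work is that, for $\mathrm{GL}_n$, the depth of a representation can be read from its parameter.

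For general $G$, Fargues and Scholze [FS] attach to each irreducible smooth $L$-representation $\pi$ a semisimple parameter
$$\phi_\pi:W_F\to \hat G(L)\rtimes Q ,$$
where $Q$ is the image of $W_F$ in $\mathrm{Aut}(\hat G)$. Whether this map has finite fibres has been open in general; see [CF1, §1.1].

**Previous results.**

* Finiteness follows where the map has been compared with a classical correspondence. This covers inner forms of $\mathrm{GL}_n$ [FS, HKW] and many classical groups over $p$-adic fields; see [DvHKZ, SW] and the references there.
* The best general result is due to Cotner and Feng [CF2]. They prove depth preservation and finiteness of fibres when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. Their method computes the parameters of representations arising from Yu's construction.
* Over function fields, [GHS] shows that many positive-depth representations have wildly ramified parameters.
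* Each fibre contains only finitely many representations *of bounded depth* [DHKM].

**New results.**

**Theorem A.** *Suppose that $\operatorname{char}F=0$, or that $p$ is good for $G$. Then the map $\pi\mapsto\phi_\pi$ has finite fibres.*

Every prime is good in type A, and every $p\ge7$ is good for every $G$. In characteristic $p$ the theorem also applies to the Genestier–Lafforgue correspondence, by [LH].

Fix a closed embedding $G\subset \mathrm{GL}_N$. For $m\geq1$ put $K_m=G(F)\cap(1+\varpi^mM_N(O_F))$. With $I_F^s$ the upper ramification groups, define
$$\operatorname{lev}(\pi)=\min\{m:\pi^{K_m}\neq0\},\qquad \operatorname{dep}(\phi)=\inf\{s\ge0:\phi(I_F^s)=1\}.$$
The level differs from the Moy–Prasad depth by a bounded amount.

**Theorem B.** *Suppose that $\operatorname{char}F=0$, or that $p$ is good for $G$ and $Z(G)$ is smooth. There is a constant $c$ such that $\operatorname{lev}(\pi)\le \operatorname{dep}(\phi_\pi)+c$ for all irreducible $\pi$.*

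Exact preservation of depth is false in general, already for $\mathrm{SL}_n$ [ABPS2].

**Corollary.** *Under the hypotheses of Theorem B, and over $\overline{\mathbb Q}_\ell$, the Fargues–Scholze morphism from the Bernstein variety to the coarse moduli space of parameters is finite.*

These results follow from a statement valid for all $F$ and $G$. Let $\mathfrak g=\operatorname{Lie}G$ and $\mathfrak g_0=\mathfrak g\cap M_N(O_F)$. Fix a linear projection $\mathrm{pr}:M_N(O_F)\to\mathfrak g_0$, and use it to view $\beta\in\mathfrak g_0^*=\mathrm{Hom}(\mathfrak g_0,O_F)$ as a linear form on matrices. Fix a character $\psi:F\to\overline{\mathbb Z}_\ell^\times$ that is trivial on $O_F$ but not on $\varpi^{-1}O_F$. For $2m\ge r$, the formula
$$\chi_{\beta,r}(g)=\psi\big(\varpi^{-r}\beta(g-1)\big)$$
defines a character of $K_m$. Call $\beta$ *nilpotent* if $0$ lies in the Zariski closure of its coadjoint orbit over $\overline F$.

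**Theorem C.** *Let $\beta\in\mathfrak g_0^*$ be non-nilpotent. There are integers $j$ and $c$ such that, for all large $r$, every irreducible $\pi$ containing the character $\chi_{\beta,r}$ of $K_{r-j}$ satisfies $\phi_\pi(I_F^{r-c})\neq1$.*

The only cases of finiteness not treated here are those in which $F$ has characteristic $2$, $3$ or $5$ and this prime is bad for $G$.

**Method.** We modify the trivial bundle at a point $\infty$ of the curve, and then modify it back at a moving point congruent to $\infty$ modulo roughly $\varpi^r$. The resulting bundle is close to trivial, and its $G(F)$-torsor can be computed to first order. An eigenvector for $\chi_{\beta,r}$ then gives a cycle class in the cohomology of a Hecke operator. This class has nontrivial monodromy as the second point moves, and a stationary phase argument shows that it is nonzero. Galois representations of small depth have no such monodromy, by the estimate underlying the Krasner–Deligne theory of close fields [De].

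The model for Theorem C is the theorem of [AGKRRV], converse to [NY], that Hecke-lisse sheaves on the moduli of bundles on an algebraic curve have nilpotent singular support.

## 2. Conventions and cited results

Fix $\sqrt q\in\overline{\mathbb Z}_\ell$ and put $k=\overline{\mathbb F}_q$. We trivialize Tate twists over $k$. Let $\Lambda$ be the quotient of $\overline{\mathbb Z}_\ell$ by a power of $\ell$ so large that **the order of the absolute Weyl group of $G$ is nonzero in $\Lambda$**. We use the étale formalism of [Sch] with coefficients in $\Lambda$.

A smooth $\Lambda[G(F)]$-module $\Pi$ gives a sheaf $\iota_!\Pi$ on $\mathrm{Bun}_G$, where $\iota:[\mathrm{pt}/G(F)]\to\mathrm{Bun}_G$ is the open stratum of trivial bundles. We use the following facts.

**(FS1)** [FS, IX.2; VI.7, VI.11]. For a representation $V$ of $\hat G\rtimes Q$, the Hecke transform $T_V(A)$ is a complex on $\mathrm{Bun}_G\times[\mathrm{pt}/W_F]$. Its pullback to $\mathrm{Bun}_G\times\mathrm{Div}^1$ is $Rp_{2*}(p_1^*A\otimes\mathcal S_V)$, where $p_1,p_2$ are the projections from the Hecke stack. The fibres of $p_2$ are $B_{\rm dR}^+$-Grassmannians.

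Let $E$ split $G$ and let $\mu$ be a cocharacter of $G_E$. The Schubert variety $\mathrm{Gr}_{\le\mu}$ is proper over $\operatorname{Spd}\breve E$. Its open cell $\mathrm{Gr}_\mu$ is cohomologically smooth with dualizing complex $\Lambda[2d]$, where $d=\dim\mathrm{Gr}_\mu$. For $V$ induced from a suitable Weyl module of $\hat G$, the pullback of $\mathcal S_V$ over $\operatorname{Spd}\breve E$ has a direct summand $\mathcal S$ that is supported on $\mathrm{Gr}_{\le\mu}$ and equals $\Lambda[d]$ on $\mathrm{Gr}_\mu$.

**(FS2)** [FS, IX.2]. Representations of $(\hat G\rtimes Q)^I$ give Hecke operators with $W_F^I$-action. This construction is monoidal, and functorial in the finite set $I$.

**(FS3)** [FS, VIII.3–4, IX.5; DHKM, §1]. On a finitely generated smooth $\overline{\mathbb Z}_\ell[G(F)]$-module, excursion operators act through an algebra $\mathrm{Exc}=\mathrm{Exc}(W_F^0/P,\hat G)$. Here $W_F^0$ is a discretization of $W_F$, and $P$ is a sufficiently small open subgroup of wild inertia, normal in $W_F$. The map
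$$\mathrm{Exc}\to\mathcal O(Z^1(W_F^0/P,\hat G))^{\hat G}$$
is a universal homeomorphism. The action is functorial and compatible with change of coefficients. On an irreducible $\pi$ it is evaluation at $\phi_\pi$.

Let $C$ be a completed algebraic closure of $F$ and put $*=\operatorname{Spa}C^\flat$. Test objects $S=\operatorname{Spa}(R,R^+)$ are affinoid perfectoid spaces over $*$. A *point* means a geometric point $\operatorname{Spa}(C',O_{C'})$, and we allow ourselves to enlarge $C'$.

For a quasicompact quasiseparated (qcqs) map $f$, the functor $Rf_*$ commutes with base change on bounded below complexes [Sch, Prop. 17.6]. Call such an $f$ *connected* if $f_*\Lambda=\Lambda$, and *acyclic* if $Rf_*\Lambda=\Lambda$. Pullback along a connected map is fully faithful on local systems.

**Lemma 2.1.** *Let $f:Y\to Z$ be a qcqs map of small v-stacks and $\mathcal L$ a local system on $Y$. If $R\Gamma(Y_z,\mathcal L)=0$ for every point $z$ of $Z$, then $R\Gamma(Y,\mathcal L)=0$.*

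*Proof.* The stalk of $Rf_*\mathcal L$ at $\operatorname{Spa}(C',C'^+)$ is the cohomology of the fibre. The map $\operatorname{Spa}(C',O_{C'})\to\operatorname{Spa}(C',C'^+)$ is acyclic, and so are its base changes. Hence all stalks vanish. ∎

## 3. Bundles close to the trivial bundle

In this section $E\subset C$ is a finite Galois extension of $F$, with uniformizer $\varpi_E$ and normalized valuation $v_E$. Put
$$\mathbb A(S)=W_{O_E}(R^+).$$
As a v-sheaf, $\mathbb A$ is a countable product of closed unit discs, so $\mathbb A\to *$ is acyclic.

Let $\xi$ generate the kernel of $\mathbb A(*)\to O_C$. Then $\xi=[\bar\xi]+\varpi_E\cdot(\text{unit})$ with $\bar\xi$ a pseudo-uniformizer. The sequence $(\varpi_E,\xi)$ is regular in $\mathbb A(S)$ in either order, and $B^+_{\rm dR}/\xi^n=(\mathbb A/\xi^n)[1/\varpi]$.

Let $X_S$ be the Fargues–Fontaine curve for $F$, and let $\infty\in X_*$ be the point given by $C$. The locus $\varpi[\bar\xi]\ne0$ in $\operatorname{Spa}\mathbb A(*)$ is étale over $X_*$. Its point $\xi=0$ maps to $\infty$ and has the same residue field. So for a large integer $\nu$, the rational subset
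$$\mathcal U=\{|\xi|\le|\varpi|^\nu\}$$
is identified with an open subset of $X_*$. Let $\mathcal V\subset X_*$ be the complement of the closed subset $\{|\xi|<|\varpi|^\nu\}\subset\mathcal U$, and put $\mathcal W=\mathcal U\cap\mathcal V$.

The preimages $\mathcal U_S,\mathcal V_S,\mathcal W_S$ in $X_S$ are quasicompact opens. Their rings of functions are Banach $F$-algebras for the supremum norm. Elements of $\mathbb A(S)$ give functions of norm at most $1$ on $\mathcal U_S$, and $\|\xi^{-1}\|=|\varpi|^{-\nu}$ on $\mathcal W_S$.

We write $O(\varpi^m)$ for a function or matrix whose norm is at most a constant times $|\varpi|^m$. The constant never depends on $S$ or on the integers $m,r,i$ used below.

**Lemma 3.1.** *There is $c_0\ge0$ with the following property. If $S$ is strictly totally disconnected and $a\in\mathcal O(\mathcal W_S)$ has $\|a\|\le|\varpi|^{c_0}$, then $a=f-f'$ with $f\in\mathcal O(\mathcal V_S)$ and $f'\in\mathcal O(\mathcal U_S)$ of norm at most $1$.*

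*Proof.* By [FS, Prop. II.2.5], $H^0(X_S,\mathcal O)=\underline F(S)$, and $H^1(X_S,\mathcal O)=0$ for such $S$. So $\mathcal O(\mathcal V_S)\oplus\mathcal O(\mathcal U_S)\to\mathcal O(\mathcal W_S)$ is onto. The open mapping theorem gives a constant for each $S$.

Suppose no constant works for all $S$. Choose counterexamples $(S_n,a_n)$ with $\|a_n\|\to0$, and a strictly totally disconnected cover $S$ of $\prod_nS_n$. Then $S$ covers each $S_n$, and for large $n$ the function $a_n$ has a decomposition of the required kind over $S$. These decompositions therefore form an $\underline{O_F}$-torsor over $S_n$. This torsor is trivial because $S_n$ is strictly totally disconnected, a contradiction. ∎

For $a\in\mathcal O(\mathcal W_S)$, the pairs $(f,f')$ with $f-f'=a$ form an $\underline F$-torsor $\mathcal P(a)$ on $S$. Let $\mathcal L(a)$ be the rank one $\Lambda$-local system obtained from it through $\psi$. We have:

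* $\mathcal L(a+a')\cong\mathcal L(a)\otimes\mathcal L(a')$.
* $\mathcal L(a)$ is trivial if $a\in\mathcal O(\mathcal U_S)$ or $\|a\|\le|\varpi|^{c_0}$.
* On a connected base, a nontrivial $\mathcal L(a)$ has no nonzero map to a constant sheaf. Indeed, its monodromy contains a $p$-power root of unity $\zeta\ne1$, and $\zeta-1\in\Lambda^\times$.

For $g\in G(\mathcal O(\mathcal W_S))$, let $\mathcal E_g$ be the $G$-bundle glued from the trivial bundles on $\mathcal V_S$ and $\mathcal U_S$. Its sections are the pairs $(h,h')$ with $h=gh'$ on $\mathcal W_S$.

For any $G$-bundle $\mathcal E$ with a trivialization on $\mathcal V_S$, let $\mathcal Q_m(\mathcal E)$ be the v-sheaf of global sections whose restriction $h$ to $\mathcal V$ satisfies $\|h-1\|\le|\varpi|^m$.

**Lemma 3.2 (linearization).** *Let $m$ be large and $\|g-1\|\le|\varpi|^{m+c_0}$. Then $\mathcal Q_m(\mathcal E_g)$ is a $\underline{K_m}$-torsor. If $2m\ge r$ and $\beta\in\mathfrak g_0^*$, the local system obtained from it through $\chi_{\beta,r}$ is $\mathcal L(\varpi^{-r}\beta(g-1))$.*

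*Proof.* The map $g\mapsto\mathrm{pr}(g-1)$ from $G$ to $\mathfrak g$ is étale at $1$. Let $\mathrm{ex}$ be its analytic local inverse. Near the identity, over any Banach $F$-algebra,
$$g-1=\mathrm{pr}(g-1)+O(\|g-1\|^2),\qquad \mathrm{ex}(Y)=1+Y+O(\|Y\|^2).\tag{3.1}$$

Let $S$ be strictly totally disconnected. By Lemma 3.1, $\mathrm{pr}(g-1)=Y-Y'$, where $Y,Y'$ are $\mathfrak g$-valued functions on $\mathcal V_S,\mathcal U_S$ of norm at most $|\varpi|^m$. Then
$$\mathrm{ex}(Y)^{-1}\,g\,\mathrm{ex}(Y')=1+O(\varpi^{2m}).$$
As $m$ is large, this element satisfies the hypothesis with $m+1$ in place of $m$. Iterating gives convergent products $h,h'$ with $h=gh'$ and $\|h-1\|\le|\varpi|^m$. Any two global sections differ by a section of $\underline{G(F)}$. This proves the first claim.

Put $a=\varpi^{-r}\beta(g-1)$. For $(h,h')\in\mathcal Q_m(\mathcal E_g)$ we have
$$\varpi^{-r}\beta(h-1)-\varpi^{-r}\beta(h'-1)=a+\varpi^{-r}\beta\big((g-1)(h'-1)\big).$$
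The last term has norm at most $|\varpi|^{c_0}$. Locally it is $f-f'$ with $f,f'$ of norm at most $1$, uniquely up to $O_F$. Subtracting $(f,f')$ gives a map $\mathcal Q_m(\mathcal E_g)\to\mathcal P(a)/\underline{O_F}$.

Replacing $h$ by $h\gamma$ with $\gamma\in K_m$ translates the image by $\varpi^{-r}\beta(\gamma-1)$, since $\|(h-1)(\gamma-1)\|\le|\varpi|^r$. This proves the second claim. ∎

For a point $\operatorname{Spa}(C',O_{C'})$, put $A'=W_{O_E}(O_{C'})$. For $x\in A'[1/\varpi\xi]$, let $\mathcal L_x$ be the local system $\mathcal L(xt)$ on $\mathbb A_{C'}$, where $t$ is the tautological section of $\mathbb A$.

**Lemma 3.3.**

1. *There is $\kappa\in E^\times$ such that, for every $C'$, the sheaf $\mathcal L_{\kappa/\xi}$ is nontrivial and $\mathcal L_{\varpi_E\kappa/\xi}$ is trivial.*
2. *For each $n\geq0$ there is $c(n)$, independent of $C'$, such that if $x\in\xi^{-n}A'[1/\varpi]$ and $\mathcal L_x$ is trivial, then $x\in\varpi^{-c(n)}\xi^{-n}A'+A'[1/\varpi]$.*
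3. *If $\mathcal L_x$ is nontrivial, then $R\Gamma(\mathbb A_{C'},\mathcal L_x)=0$.*

*Proof.* The set $J$ of those $x$ for which $\mathcal L_x$ is trivial is an $A'$-module. It contains $A'[1/\varpi]$, and it contains $\varpi^{c_0+n\nu}\xi^{-n}A'$ for all $n$.

(1) Triviality is insensitive to enlarging $C'$, so take $C'=C^\flat$. It suffices to show that $\kappa/\xi\notin J$ when $|\kappa|$ is large.

The torsor $\mathcal P(\kappa t/\xi)$ consists of the sections of $\mathcal O(\infty)$ with polar part $\kappa t/\xi$. So it is pulled back from the $\underline F$-torsor
$$\mathcal{BC}(\mathcal O(\infty))\to(\mathbb G_{a,C})^{\rm an}$$
given by the polar part. The total space is a perfectoid open disc [FS, II.2.2–II.2.3], hence is connected. The associated local system is therefore nontrivial on the affine line, and so on all large closed discs. Finally, $t\mapsto\kappa t\bmod\xi$ maps $\mathbb A$ onto the disc of radius $|\kappa|$. This map is a torsor under $\xi\mathbb A$, so it is connected.

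(2) We induct on $n$; the case $n=0$ is trivial. Let $x=a\xi^{-n}\in J$. Then $a/\xi\in J$. Since $A'/\xi$ is a valuation ring and $\kappa/\xi\notin J$, we get $a\in\kappa A'+\xi A'[1/\varpi]$. Thus
$$x=\kappa a_0\xi^{-n}+x',\qquad a_0\in A',\quad x'\in\xi^{1-n}A'[1/\varpi].$$
A fixed power $\varpi^{c'}$ multiplies the first term into $J$. Hence $\varpi^{c'}x'\in J$, and the induction hypothesis applies.

(3) The pullback of $\mathcal L_x$ under addition is $\mathcal L_x\boxtimes\mathcal L_x$. Pushing forward along the first projection gives $\mathcal L_x\otimes\underline{H^n}\cong\underline{H^n}$, where $H^n=H^n(\mathbb A_{C'},\mathcal L_x)$. Since $\mathcal L_x$ has no nonzero map to a constant sheaf, $H^n=0$. ∎

We now move the point $\infty$. Let $0\ne\epsilon\in O_E$ satisfy $|\epsilon|<|\varpi|^\nu$. Let $D$ be a copy of $\mathbb A$ with coordinate $\delta$, and put
$$\xi_\delta=\xi+\epsilon\delta .$$
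This element is primitive of degree one. It defines an untilt over $\breve E$, and hence maps $D\to\operatorname{Spd}\breve E\to\mathrm{Div}^1$. The corresponding divisor is cut out by $\xi_\delta$ in $\mathcal U_S$ and does not meet $\mathcal V_S$.

A smooth $\Lambda[W_F]$-module $M$ defines a sheaf on $\mathrm{Div}^1$. Write $M_D$ for its pullback to $D$.

**Lemma 3.4 (close fields).** *Put $u=v_E(\epsilon)-1$. If $I_E^u$ acts trivially on $M$, then $\mathrm{Hom}(\mathcal L_{\kappa/\xi},M_D)=0$.*

*Proof.* Let $E'/\breve E$ be finite Galois with $\mathrm{Gal}(E'/\breve E)^u=1$. We show that $D\to\operatorname{Spd}\breve E$ lifts to $\operatorname{Spd}E'$.

Let $P$ be the minimal polynomial of a uniformizer of $E'$, and lift that uniformizer to $a\in\mathbb A(*)$. Then $P(a)\in\xi\mathbb A$, so $P(a)$ is divisible by $\epsilon$ modulo $\xi_\delta$. Thus $a$ defines a map from $D$ to the affinoid $\{|P|\le|\epsilon|\}$ over $\breve E$.

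By [Se, IV, §3, Lemma 3], if $\rho$ is a root of $P$ nearest to an integral element $x$, then
$$v_E(P(x))=1+\varphi_{E'/\breve E}\big(v_{E'}(x-\rho)-1\big),$$
where $\varphi$ is the Herbrand function. Since $\mathrm{Gal}(E'/\breve E)^u=1$, the affinoid is geometrically a disjoint union of discs, one around each root. It therefore maps to $\operatorname{Spa}E'$.

Consequently $M_D$ is a filtered union of constant sheaves on the quasicompact space $D$. Now use Lemma 3.3(1). ∎

## 4. The test family attached to $\beta$

Fix a non-nilpotent $\beta\in\mathfrak g_0^*$. Nothing in this section depends on $r$.

**Lemma 4.1.** *There are a finite Galois extension $E/F$, a split reductive $O_E$-model $\mathcal G$ of $G_E$ with split maximal torus $T$, and $b\in E^\times$, with the following properties. The form $\beta_1=\beta/b$ lies in $(\operatorname{Lie}\mathcal G)^*$. Its reduction $\lambda$ modulo $\varpi_E$ is nonzero and vanishes on every root space.*

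*Proof.* Start with a Chevalley model over a splitting field. Over $\overline F$, some conjugate of $\beta$ vanishes on the positive root spaces. Indeed, the Grothendieck–Springer map to the dual Lie algebra is proper over $\mathbb Z$ and surjective in characteristic $0$, so it is surjective.

A regular cocharacter contracts this conjugate to its component on $\operatorname{Lie}T$. That component is nonzero, because $\beta$ is not nilpotent. Hence some conjugate of $\beta$ has all its root coordinates strictly smaller than its largest toral coordinate.

This is an open condition on the conjugating element, and $G(F^{\rm sep})$ is dense in $G(\overline F)$ for the valuation topology. So we may take the conjugating element in some $G(E)$. Transport the model by it, and let $b$ be a largest toral coordinate. ∎

We apply §3 with this $E$. Write $u_\alpha$ for the root subgroups, $e_\alpha$ for the root vectors, and $h_\alpha=[e_\alpha,e_{-\alpha}]$ for the differential of $\alpha^\vee$. Write $\dot\mu\in\operatorname{Lie}T$ for the differential of a cocharacter $\mu$.

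Let $H\subset\mathcal G_k$ be the reduced identity component of the stabilizer of $\lambda$. It contains $T$. It contains $u_\alpha$ exactly when $\lambda(h_\alpha)=0$, because
$$\mathrm{Ad}(u_\alpha(t))e_{-\alpha}=e_{-\alpha}+th_\alpha-t^2e_\alpha$$
and $u_\alpha$ does not change the toral component of any other basis vector. The root set $\Phi_H=\{\alpha:\lambda(h_\alpha)=0\}$ is symmetric, so $H$ is reductive.

Choose $\mu\in X_*(T)$ of minimal length, for a Weyl-invariant inner product, subject to
$$\lambda(\dot\mu)\ne0 .$$
Put $n_\alpha=\langle\alpha,\mu\rangle$. Then $n_\alpha\le1$ for $\alpha\in\Phi_H$, since otherwise $\mu-\alpha^\vee$ would be shorter and give the same value of $\lambda$. Put
$$\Psi_0=\{\alpha\in\Phi_H:n_\alpha>0\},\qquad \Psi_1=\{\alpha\notin\Phi_H:n_\alpha>0\},$$
$$d_0=|\Psi_0|,\qquad d_1=\sum_{\alpha\in\Psi_1}n_\alpha,\qquad d=d_0+d_1=\dim\mathrm{Gr}_\mu .$$
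Fix $n\ge1$ with $n\ge n_\alpha$ for all $\alpha$.

### The base

For an affine $k$-scheme $Z$, put $Z^\diamond(S)=Z(R^+)$. Embed $\mathcal T=T_k^\diamond$ in $T(\mathbb A)$ by Teichmüller lifts. Define
$$\tilde B=\{y\in\mathcal G(\mathbb A):\ y\bmod\varpi_E\in H^\diamond\},$$
$$\tilde B_0=\{y\in\tilde B:\ \beta(\mathrm{Ad}(y)e_\alpha)=0\text{ for all }\alpha\in\Psi_1\}.$$
Put $B=\tilde B/\mathcal T$ and $B_0=\tilde B_0/\mathcal T$. These are qcqs v-sheaves, and the quotient maps are connected. By the definition of $H$,
$$\beta_1(\mathrm{Ad}(y)Y)\equiv\lambda(Y)\pmod{\varpi_E}\qquad\text{for } y\in\tilde B,\ Y\in\operatorname{Lie}\mathcal G\otimes\mathbb A.\tag{4.1}$$

For a $\mathcal T$-space $Z$, write ${}^BZ=\tilde B\times^{\mathcal T}Z$. Let $\mathbb V$ be the vector group $\bigoplus_{\alpha\in\Psi_0}(B_{\rm dR}^+/\xi)\,e_\alpha$. Let $\mathrm{eu}\in H^{2d_0}(B,\Lambda)$ be the Euler class of the vector bundle ${}^B\mathbb V$.

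**Lemma 4.2.** *The restriction of $\mathrm{eu}$ to $B_0$ is nonzero.*

*Proof.* We first show that $\tilde B_0\to H^\diamond$ is acyclic. Lift a section of $H^\diamond$ to $y_0\in\mathcal G(\mathbb A)$. Using the big cell, write the other lifts as $y_0g(\varpi_Ex)$ with coordinates $x\in\mathbb A^{\dim G}$.

By (4.1), the equation $\beta_1(\mathrm{Ad}(y)e_\alpha)=0$ is divisible by $\varpi_E$. After division, its reduction modulo $\varpi_E$ reads $\lambda(h_\alpha)x_{-\alpha}=\text{constant}$. For $\alpha\in\Psi_1$ we have $\lambda(h_\alpha)\neq0$. By Hensel's lemma, these equations have a unique solution $(x_{-\alpha})_{\alpha\in\Psi_1}$ for each value of the other coordinates. So the fibres are products of copies of $\mathbb A$.

Thus $B_0\to(H/T)^\diamond$ is acyclic. The target is the generic fibre of a smooth affine formal scheme with special fibre $H/T$, and its nearby cycles are trivial [Hu, §3.5]. Therefore $H^*(B_0,\Lambda)=H^*(H/T,\Lambda)$. This is also the cohomology of the flag variety of $H$.

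The map $t\mapsto[t]\bmod\xi$ is compatible with the $\ell$-power Kummer sequences. So $\mathrm{eu}$ corresponds, up to sign, to $\prod_{\alpha\in\Psi_0}c_1(\alpha)$. This class divides the product of the $c_1(\alpha)$ over a positive system of $\Phi_H$ containing $\Psi_0$. Up to sign, that product is the Euler class of the flag variety, which is the order of the Weyl group of $H$ times the class of a point. It is nonzero by the choice of $\Lambda$. ∎

### Neighbourhoods in the Schubert cell

In this subsection the Grassmannian is taken at the point $\infty$. Let $U\subset\mathcal G$ be the unipotent group with roots $\Psi_0\cup\Psi_1$. Roots in $\Psi_0$ have $n_\alpha=1$, so the $\Psi_0$-coordinates define a homomorphism $U\to\mathbb G_a^{\Psi_0}$. Its kernel $U_1$ has roots $\Psi_1$. Consider the orbits
$$\mathcal N_1=L^+U_1\cdot\mu(\xi)\ \subset\ \mathcal N=L^+U\cdot\mu(\xi)\ \subset\ \mathrm{Gr}_\mu .$$
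In either group, the stabilizer of $\mu(\xi)$ is the product of the corresponding $u_\alpha(\xi^{n_\alpha}B^+_{\rm dR})$.

The orbit $\mathcal N$ is open in $\mathrm{Gr}_\mu$, being the preimage of the big cell in the partial flag variety. Modulo $\xi^n$, the groups and the stabilizers are iterated extensions of affine lines. As in [FS, Prop. VI.2.4], it follows that $\mathcal N_1$ is cohomologically smooth of dimension $d_1$.

The $\Psi_0$-coordinates give a $\mathcal T$-equivariant map $\mathcal N\to\mathbb V$. By homogeneity it is v-locally a product with fibre $\mathcal N_1$, so it is cohomologically smooth. Its zero fibre is $\mathcal N_1$, whose dualizing complex is therefore $\Lambda[2d_1]$.

For $a\ge1$, let $\Omega_a\subset\mathcal N_1$ be the orbit of $\mu(\xi)$ under the congruence subgroup
$$U_1(\varpi^a\mathbb A)=\prod_{\alpha\in\Psi_1}u_\alpha(\varpi^a\mathbb A).$$

**Lemma 4.3.**

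1. *$\Omega_a$ is a $\mathcal T$-stable quasicompact open subset of $\mathcal N_1$, and $U_1(\varpi^a\mathbb A)\to\Omega_a$ is connected.*
2. *The closure $\overline\Omega_{a+n}$ in $\mathrm{Gr}_{\le\mu}$ is proper and is contained in $\Omega_a$.*
3. *If a point $\prod u_\alpha(\varpi^az_\alpha)\,\mu(\xi)$ of $\Omega_a$ is not in $\Omega_{a+n}$, then $z_\alpha\notin(\varpi^n,\xi^{n_\alpha})$ for some $\alpha$.*

*Proof.* (1) The subsheaf $\mathbb A/\xi^n\subset B_{\rm dR}^+/\xi^n$ is open. For $n=1$ it is the closed unit disc in the affine line. The general case follows by induction on $n$, since openness is v-local.

So $U_1(\varpi^a\mathbb A)$ has open image in $U_1(B_{\rm dR}^+/\xi^n)$. The orbit map from the latter group to $\mathcal N_1$ is cohomologically smooth, hence open [Sch, Prop. 23.11]. Quasicompactness and $\mathcal T$-stability are clear. Finally, $U_1(\varpi^a\mathbb A)\to\Omega_a$ is a torsor under $\prod u_\alpha(\varpi^a\xi^{n_\alpha}\mathbb A)$, which as a sheaf is a product of copies of $\mathbb A$.

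(2) The closure of a quasicompact open consists of its specializations. It is stable under generization, so it defines a closed subsheaf of the proper diamond $\mathrm{Gr}_{\le\mu}$.

Let $\operatorname{Spa}(C',C'^+)$ map to the closure. Its rank one point is $\prod u_\alpha(\varpi^{a+n}z_\alpha)\mu(\xi)$ with $z_\alpha\in A'$. We have $\varpi^n\in(\xi^n,[\bar\xi])$ and $[\bar\xi]A'\subset W_{O_E}(C'^+)$. So modulo $\xi^n$ the coordinates lie in $\varpi^aW_{O_E}(C'^+)$. By separatedness, the whole of $\operatorname{Spa}(C',C'^+)$ maps to $\Omega_a$.

(3) Otherwise $\prod u_\alpha(\varpi^az_\alpha)$ is congruent modulo $\varpi^{a+n}$ to an element of the stabilizer of $\mu(\xi)$ in $U_1(A')$. ∎

## 5. Stationary phase

The assignment $y\mapsto\mathcal E_{y\mu(\xi)^{-1}}$ descends to a map
$$\eta:B\to\mathrm{Bun}_G .$$
Indeed, $\mathcal T$ commutes with $\mu(\xi)$, so multiplying $y$ on the right by $\mathcal T$ only changes the trivialization on $\mathcal U$.

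Choose $V$ and $\mathcal S$ for $\mu$ as in (FS1). For a smooth $\Lambda[G(F)]$-module $\Pi$, put
$$M(\Pi)=H^d\big(B,\eta^*T_V(\iota_!\Pi)\big).$$
Since $B$ is qcqs, this is the stalk of an étale sheaf on $[*/W_F]$. So it is a smooth representation of $W_F$.

**Proposition 5.1.** *There are integers $j,c$ such that the following holds for all large $r$. If $\chi_{\beta,r}$ is a direct summand of $\Pi|_{K_{r-j}}$, then $I_F^{r-c}$ acts nontrivially on $M(\Pi)$.*

*Proof.* We use a positive integer $i$ that depends only on the data of §4; it is fixed in Step 3. We then take $r$ large in terms of $i$. Put
$$a=r-3i,\qquad \epsilon=\kappa\varpi^r/\beta(\dot\mu),$$
and form the family $D$ of §3 with this $\epsilon$.

**Step 1: the Hecke correspondence.** The bundle $\mathcal E_{y\mu(\xi)^{-1}}$ is trivialized on $\mathcal U$, which contains the divisor $\xi_\delta=0$. Its modifications at this divisor, bounded by $\mu$, are therefore parametrized by the proper map
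$$f:\mathcal Y={}^B(\mathrm{Gr}_{\le\mu,D})\longrightarrow B\times D .$$
Let $\mathcal E$ be the modified bundle over $\mathcal Y$. Let $\mathcal F$ be the pullback of $\iota_!\Pi$ along its classifying map $\mathcal Y\to\mathrm{Bun}_G$. By (FS1) and base change,
$$R^d(\mathrm{pr}_D\circ f)_*(\mathcal F\otimes\mathcal S)\ \text{ is a direct summand of }\ M(\Pi)_D .\tag{5.1}$$

The bundle $\mathcal E$ is canonically trivialized on $\mathcal V$. At $(y,z\mu(\xi_\delta))$, with $z\in U(\mathbb A)$, it is $\mathcal E_{y\mu(\xi)^{-1}z\mu(\xi_\delta)}$. Changing the trivialization on $\mathcal U$ alone identifies it with $\mathcal E_g$, where
$$g=y\,\mu(\xi)^{-1}z\,\mu(\xi_\delta)\,y^{-1}.$$

We use two loci in $\mathcal Y$.

* The first is the section $\sigma:B\times D\to\mathcal Y$ given by $z=1$. On it,
$$g=y\,\mu(1+\epsilon\delta/\xi)\,y^{-1}=1+\epsilon\delta\xi^{-1}\mathrm{Ad}(y)\dot\mu+O(\varpi^{2r}).\tag{5.2}$$
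* The second is ${}^B\Omega_a$, inside the fibre $\mathcal Y_0$ over $\delta=0$. On it, with $z=\prod u_\alpha(\varpi^az_\alpha)$,
$$g=1+\varpi^a\xi^{-n}\mathrm{Ad}(y)Z+O(\varpi^{2a}),\qquad Z=\sum_{\alpha\in\Psi_1}z_\alpha\xi^{n-n_\alpha}e_\alpha .\tag{5.3}$$

The error terms are uniform because the matrix entries of $\mathcal G(\mathbb A)$ are uniformly bounded, and so is $\xi^{-1}$ on $\mathcal W$.

On both loci $g=1+O(\varpi^a)$. So there is a constant $c_1$ such that Lemma 3.2 applies with $m=a-c_1$. Put $j=3i+c_1$, so that $m=r-j$.

On both loci, $\mathcal Q_m(\mathcal E)$ is then a $K_m$-torsor, and $\mathcal F$ is the sheaf associated with this torsor and $\Pi|_{K_m}$. The summand $\chi_{\beta,r}$ gives a rank one direct summand $\mathcal M$ of $\mathcal F$ on each locus. These summands agree on the intersection, because $\mathcal Q_m(\mathcal E)$ depends only on the trivialization on $\mathcal V$. In the coordinates $(y,z,\delta)$,
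$$\mathcal M\cong\mathcal L\big(\varpi^{-r}\beta(g-1)\big).$$

**Step 2: a class with nontrivial monodromy.** By (4.1) and $\lambda(\dot\mu)\neq0$,
$$\beta(\mathrm{Ad}(y)\dot\mu)=\beta(\dot\mu)\,(1+\varpi_Es(y))\qquad\text{with } s(y)\in\mathbb A .$$
By (5.2), for large $r$ the pullback of $\mathcal M$ to $\tilde B\times D$ is
$$\mathcal L(\kappa\delta/\xi)\otimes\mathcal L(\varpi_E\kappa\,s(y)\delta/\xi).$$
The second factor is trivial by Lemma 3.3(1). As $\tilde B\to B$ is connected, we get
$$\sigma^*\mathcal M\cong\mathrm{pr}_D^*\mathcal L_{\kappa/\xi}.$$

The section $\sigma$ lies in the open cell, which is smooth of relative dimension $d$ and on which $\mathcal S=\Lambda[d]$. Its cycle class is thus a map $\sigma_*\Lambda[-d]\to\mathcal S$. Tensor this map with $\mathcal F$ and precompose with $\sigma^*\mathcal M\to\sigma^*\mathcal F$. We obtain
$$\sigma_*\mathrm{pr}_D^*\mathcal L_{\kappa/\xi}[-d]\longrightarrow\mathcal F\otimes\mathcal S,$$
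and hence a map
$$\Gamma:\mathcal L_{\kappa/\xi}\longrightarrow R^d(\mathrm{pr}_D\circ f)_*(\mathcal F\otimes\mathcal S).$$

It suffices to prove that $\Gamma\neq0$. Indeed, (5.1) and Lemma 3.4 then show that $I_E^u$ acts nontrivially on $M(\Pi)$, where $u=v_E(\epsilon)-1$. Moreover
$$I_E^u\subset I_F^{u/e(E/F)}\subset I_F^{r-c}$$
for a constant $c$ independent of $r$.

**Step 3: vanishing away from the stationary locus.** Put $\mathcal Z={}^B\overline\Omega_{a+n}$. We claim that, for $i$ large enough,
$$R\Gamma\big({}^B\Omega_a\smallsetminus\mathcal Z,\ \mathcal M\big)=0.\tag{5.4}$$

Apply Lemma 2.1 to the projection onto $[(\Omega_a\smallsetminus\overline\Omega_{a+n})/\mathcal T]$. We may thus fix a point $z\mu(\xi)\notin\Omega_{a+n}$ over some $C'$. The fibre is $\tilde B_{C'}$. By (5.3), for $r$ large in terms of $i$, the sheaf on it is
$$\mathcal M_z=\mathcal L\big(\varpi^{-3i}\xi^{-n}\beta(\mathrm{Ad}(y)Z)\big).$$

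By Lemma 4.3(3), some coordinate of $Z$ is not in $(\varpi^n,\xi^n)$. So we can write
$$Z\equiv\varpi_E^vZ'\pmod{\xi^n},\qquad 0\le v<v_E(\varpi^n),$$
where $Z'$ has coordinates in $A'$ and $Z'_\gamma\notin(\varpi_E,\xi^n)$ for some $\gamma\in\Psi_1$. The last condition persists when $C'$ is enlarged.

Consider
$$\rho:\tilde B_{C'}\times\mathbb A\to\tilde B_{C'},\qquad(y,t)\mapsto y\,u_{-\gamma}(\varpi^{2i}t).$$
This map has the section $t=0$, so it suffices to show that $\rho^*\mathcal M_z$ has no cohomology. By Lemma 2.1 again, we may fix a point $y$. We have
$$\mathrm{Ad}(u_{-\gamma}(\varpi^{2i}t))Z=Z+\varpi^{2i}t\,[e_{-\gamma},Z]+O(\varpi^{4i}).$$
The first term contributes a constant sheaf. The last contributes $\mathcal L(O(\varpi^i))$, which is trivial for large $i$. So the restriction of $\rho^*\mathcal M_z$ to $\{y\}\times\mathbb A$ is $\mathcal L_x$, with
$$x=\varpi^{-i}\,b\,\varpi_E^v\,\xi^{-n}x_0,\qquad x_0=\beta_1\big(\mathrm{Ad}(y)[e_{-\gamma},Z']\big).$$

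By (4.1), $x_0\equiv-\lambda(h_\gamma)Z'_\gamma\pmod{\varpi_E}$. Since $\lambda(h_\gamma)\ne0$, we have $x_0\notin(\varpi_E,\xi^n)$. Take $i$ also so large that
$$|\varpi^{-i}b\,\varpi^n|>|\varpi^{-c(n)}| .$$
Then $\mathcal L_x$ is nontrivial by Lemma 3.3(2), and it has no cohomology by Lemma 3.3(3). The conditions on $i$ do not involve $r,y,z$ or $C'$. This proves (5.4).

**Step 4: the class is nonzero.** Fix a basis of the stalk of $\mathcal L_{\kappa/\xi}$ at $\delta=0$. This trivializes $\mathcal M$ along the section $\sigma_0:B\to\mathcal Y_0$. By base change, the stalk of $\Gamma$ at $0$ is a class in $H^d(\mathcal Y_0,\mathcal F\otimes\mathcal S)$.

Restrict this class to ${}^B\Omega_a$ and apply the projection $\mathcal F\to\mathcal M$. By construction, the result is the image of a class $\tau$ under
$$H^{2d}_{\sigma_0}({}^B\Omega_a,\mathcal M)\longrightarrow H^{2d}_{\mathcal Z}({}^B\Omega_a,\mathcal M)\longrightarrow H^{2d}({}^B\Omega_a,\mathcal M).$$
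Here $\tau$ is the restriction to ${}^B\Omega_a$ of the cycle class of $\sigma_0$ in ${}^B\mathcal N$, tensored with the trivialization of $\sigma_0^*\mathcal M$. The second arrow is an isomorphism by (5.4). So it remains to show that $\tau$ has nonzero image in the middle group.

Restrict from $B$ to $B_0$. For $y\in\tilde B_0$ we have $\beta(\mathrm{Ad}(y)Z)=0$ for every $Z$. By (5.3), $\mathcal M$ is then trivial on $\tilde B_0\times U_1(\varpi^a\mathbb A)$. By Lemma 4.3(1) and the connectedness of $\mathcal T$, it is trivial on ${}^B\Omega_a|_{B_0}$. Choose the trivialization extending the given one along $\sigma_0$.

The space ${}^B\Omega_a|_{B_0}$ is cohomologically smooth of dimension $d_1$ over $B_0$. Its closed subspace $\mathcal Z|_{B_0}$ is proper over $B_0$, by Lemma 4.3(2). So there is a trace map
$$H^{2d}_{\mathcal Z}\big({}^B\Omega_a|_{B_0},\Lambda\big)\longrightarrow H^{2d_0}(B_0,\Lambda).$$

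Now ${}^B\mathcal N_1\subset{}^B\mathcal N$ is the pullback of the zero section of ${}^B\mathbb V$ under a cohomologically smooth map. By the self-intersection formula, $\tau$ is therefore $\mathrm{eu}$ times the cycle class of $\sigma_0$ in ${}^B\Omega_a$, up to a unit. The cycle class of a section has trace $1$. So the trace of $\tau$ is a unit times $\mathrm{eu}|_{B_0}$, which is nonzero by Lemma 4.2. Hence $\Gamma\neq0$. ∎

## 6. Proofs of the theorems

We need a Cayley–Hamilton relation for Hecke operators. The idea is due to V. Lafforgue [La]; see [Ko] for the version for local Shimura varieties. We include a proof that works for all $\ell$.

**Lemma 6.1.** *Let $V$ have rank $N_V$ and let $w\in W_F$. Let $S_t$ be the excursion operator attached to $\phi\mapsto\operatorname{tr}(\phi(w)\mid\wedge^tV)$. Then*
$$\sum_{t=0}^{N_V}(-1)^t\,T_V(S_t)\,w^{N_V-t}=0\qquad\text{on }T_V(A).$$

*Proof.* Put ${}^LG=\hat G\rtimes Q$, over $\mathbb Z_\ell[\sqrt q]$. For a representation $U$ of $({}^LG)^2$, (FS2) identifies $T_U$ with the Hecke operator of the diagonal restriction of $U$. The element $(w,1)$ acts on $T_U$, naturally in $U$ and compatibly with tensor products.

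Given diagonally equivariant maps $x:V\to U$ and $y:U\to V$, put
$$f(g)=y\circ(g,1)\circ x\in\operatorname{End}V,\qquad\Theta=T_y\circ(w,1)\circ T_x .$$
The operator $\Theta$ depends only on the function $f$. Indeed, by Frobenius reciprocity $y$ is an $({}^LG)^2$-equivariant map $U\to\mathcal O({}^LG)\otimes V$ followed by evaluation at $1$. The composite of that map with $x$ is $f$. By naturality, $\Theta$ can be computed in any finite subrepresentation of $\mathcal O({}^LG)\otimes V$ containing the image of $f$.

Direct sums show that $f\mapsto\Theta$ is linear. It is also multiplicative. Given two triples, take $U_1\otimes(1\boxtimes V^*)\otimes U_2$ with the maps
$$(x_1\otimes1\otimes x_2)\circ(\mathrm{coev}\otimes1),\qquad(1\otimes\mathrm{ev})\circ(y_1\otimes1\otimes y_2).$$
By the triangle identity for duals, this triple has function $f_1f_2$ and operator $\Theta_1\Theta_2$.

The function $g\mapsto g$ gives $w$, and $g\mapsto\operatorname{tr}(\wedge^tg)\cdot\mathrm{id}$ gives $T_V(S_t)$. Now apply the usual Cayley–Hamilton theorem. ∎

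**Proof of Theorem C.** Take $V,j,c$ from Proposition 5.1, and take $r$ large, with $s=r-c>0$. Suppose that $\pi$ contains $\chi_{\beta,r}$ and that $\phi_\pi(I_F^s)=1$.

Let $\Pi_0=\text{c-Ind}_{K_{r-j}}^{G(F)}\chi_{\beta,r}$, with coefficients in $\overline{\mathbb Z}_\ell$. Then $\pi$ is a quotient of $\Pi_0\otimes L$. Choose $P$ for $\Pi_0$ as in (FS3).

The image of $I_F^s$ in $W_F/P$ is a finite $p$-group, and $p$ is invertible in $\overline{\mathbb Z}_\ell$. So the parameters trivial on $I_F^s$ form an open and closed subscheme of $Z^1(W_F^0/P,\hat G)$. Let $\mathbf e\in\mathrm{Exc}$ be the corresponding idempotent. It acts as $1$ on $\pi$, so it does not kill the standard generator of $\Pi_0$.

The $\chi_{\beta,r}$-isotypic part of $\mathbf e\Pi_0$ is therefore nonzero. It is a direct summand of a free module over the local ring $\overline{\mathbb Z}_\ell$, so it is free. Hence $\Pi=\mathbf e\Pi_0\otimes\Lambda$ satisfies the hypothesis of Proposition 5.1.

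Let $w\in I_F^s$. The element $\mathbf e\big(S_t-\binom{N_V}{t}\big)$ vanishes on $Z^1$, so it is nilpotent by (FS3). By Lemma 6.1, $(w-1)^{N_V}$ acts on $M(\Pi)$ as a sum of commuting nilpotent operators. Thus $w$ is unipotent on $M(\Pi)$.

But $w$ lies in a pro-$p$ group acting smoothly, and $p\in\Lambda^\times$. So $w$ acts trivially. This contradicts Proposition 5.1. ∎

The hypotheses on $F$ and $G$ enter only through the next lemma.

**Lemma 6.2.** *Under the hypotheses of Theorem B, every nilpotent $\beta\in\mathfrak g^*$ is contracted to $0$ by a cocharacter of $G$ defined over $F$.*

*Proof.* In characteristic $0$ this is Kempf's theorem [Ke].

In characteristic $p$, the form $\beta$ vanishes on $\operatorname{Lie}Z(G)$, because $G$ acts trivially on that subspace. Since $Z(G)$ is smooth, $\mathfrak g/\operatorname{Lie}Z(G)=\operatorname{Lie}G_{\rm ad}$. A multiple of any cocharacter of $G_{\rm ad}$ lifts to $G$, so we may assume that $G$ is adjoint.

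The existence of a rational contracting cocharacter descends along separable algebraic extensions (Hesselink; see [BMRT, Thm. 4.7]). So we may work over $F^{\rm sep}$ and assume that $G$ is split and simple.

If $G=\mathrm{PGL}_n$, then $\mathfrak g^*=\mathfrak{sl}_n$, and a nilpotent matrix can be made strictly triangular over any field. Otherwise $p$ is very good. Then $\mathfrak g^*\cong\mathfrak g$ and the nilpotent orbits are separable, so [Mc, Thm. 26] provides a rational cocharacter acting on $\beta$ with weight $2$. ∎

**Proof of Theorem B.** Suppose that the theorem fails. Then there is a sequence of irreducible representations $\pi_t$, of levels $r_t$, with $r_t-\operatorname{dep}(\phi_{\pi_t})\to\infty$. In particular $r_t\to\infty$.

For large $r$ and $m=\lceil r/2\rceil$, (3.1) shows that $g\mapsto\mathrm{pr}(g-1)$ induces an isomorphism
$$K_m/K_r\cong\varpi^m\mathfrak g_0/\varpi^r\mathfrak g_0 .$$
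So $\pi_t^{K_{r_t}}$ contains a character $\chi_{\beta_t,r_t}$ of $K_{\lceil r_t/2\rceil}$, for some $\beta_t\in\mathfrak g_0^*$. Since $\mathfrak g_0^*$ is compact, we may assume that $\beta_t\to\beta$. Then, for each fixed $j$ and all large $t$,
$$\pi_t\ \text{ contains the character }\chi_{\beta,r_t}\text{ of }K_{r_t-j}.\tag{6.1}$$

If $\beta$ is not nilpotent, Theorem C gives $\operatorname{dep}(\phi_{\pi_t})\ge r_t-c$ for large $t$. This is a contradiction.

If $\beta$ is nilpotent, Lemma 6.2 gives $g\in G(F)$ with $\beta(\mathrm{Ad}(g)\mathfrak g_0)\subset\varpi O_F$. Choose $j$ with $gK_{r-1}g^{-1}\subset K_{r-j}$ for all large $r$. For $\gamma\in K_{r-1}$, (3.1) gives
$$\beta(g\gamma g^{-1}-1)=\beta\big(\mathrm{Ad}(g)\,\mathrm{pr}(\gamma-1)\big)+O(\varpi^{2r}),$$
which lies in $\varpi^rO_F$ when $r$ is large. So $\chi_{\beta,r}$ is trivial on $gK_{r-1}g^{-1}$. By (6.1), $\pi_t$ has level at most $r_t-1$ for large $t$. This is again a contradiction. ∎

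**Proof of Theorem A.** First assume the hypotheses of Theorem B, and fix $\phi$. There is then an $r$ such that $\pi^{K_r}\ne0$ whenever $\phi_\pi=\phi$.

The integral Hecke algebra $\mathcal H$ of $(G(F),K_r)$ is a finite module over the excursion algebra. This is established in the proof of [DHKM, Thm. 1.2]. The representations in the fibre over $\phi$ give pairwise non-isomorphic simple modules over the finite-dimensional algebra $\mathcal H\otimes_{\mathrm{Exc},\phi}L$. So the fibre is finite.

It remains to treat the case where $\operatorname{char}F=p$ is good and $Z(G)$ is not smooth. Embed $Z(G)$ in an $F$-torus $Z'$ and put $G'=(G\times Z')/Z(G)$. The centre of $G'$ is the torus $Z'$, so Theorem A holds for $G'$.

Every irreducible $\pi$ of $G(F)$ occurs in the restriction of an irreducible $\pi'$ of $G'(F)$, and such restrictions have finite length [Si, HV]. By [FS, Thm. I.9.6], $\phi_{\pi'}$ lifts $\phi_\pi$.

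Up to conjugacy, two lifts of $\phi$ differ by a cocycle with values in the dual of the torus $G'/G$. This cocycle is the parameter of a character of $(G'/G)(F)$. Twisting by that character does not change the restriction to $G(F)$, and it is compatible with parameters [FS, Thm. I.9.6].

So all $\pi$ with $\phi_\pi=\phi$ occur in the restrictions of representations $\pi'$ having one fixed parameter. There are finitely many such $\pi'$, and hence finitely many $\pi$. ∎

**Proof of the Corollary.** The depth is bounded on each connected component of the coarse moduli space. By Theorem B, only finitely many Bernstein components lie over that component. On each of them the morphism is finite [Ha, Lemma 1.6.4]. ∎
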